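\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\prf}{\noindent{\bf Proof.}\ }
\newcommand{\T}{\mathcal T}
\newcommand{\Tbar}{\overline{\mathcal T}}
\newcommand{\U}{\mathcal U}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\hess}{\operatorname{Hess}}
\newcommand{\grad}{\operatorname{grad}}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem*{theorem'}{Theorem}
\newtheorem*{corollary'}{Corollary}

\begin{document}

\title{Ergodicity of the Weil--Petersson frame flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Weil--Petersson (WP) metric on the moduli space of Riemann surfaces is K\"ahler, so parallel transport along geodesics defines a flow on unitary frames. We prove that this flow is ergodic and Bernoulli, for every genus and number of punctures and on every finite cover of moduli space. This extends the theorem of Burns, Masur and Wilkinson on the WP geodesic flow. The known ergodicity theorems for unitary frame flows in variable curvature concern closed manifolds and restrict the dimension or the pinching. We use instead the strata of the metric completion. Geodesics that follow a stratum for a long time produce rotations of its normal lines and the Riemannian holonomy of its factors. No proper reduction of the frame bundle is compatible with all of these transformations.
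\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}
Write $\T$ for the Teichm\"uller space of a surface of genus $g$ with $n$ punctures, and $N=3g-3+n\ge1$ for its complex dimension. The WP metric is K\"ahler, incomplete and negatively curved, and moduli space has finite volume. Almost every geodesic is defined for all time. Burns, Masur and Wilkinson proved that the geodesic flow is ergodic and Bernoulli, \cite{BMW}.

A frame flow records the parallel transport along a geodesic as well as its tangent. Its ergodicity does not follow from negative curvature. For example, on a K\"ahler manifold the orthonormal frame flow preserves the complex structure, and the natural question concerns unitary frames. Brin and Gromov proved that the unitary frame flow of a closed negatively curved K\"ahler manifold is ergodic if the complex dimension is odd or equal to two, \cite{BG}. Ceki\'c, Lefeuvre, Moroianu and Semmelmann treated even dimensions other than $4$ and $28$ under a strong pinching hypothesis, \cite{CLMS}.

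These arguments start from Brin's theorem that a frame flow which is not ergodic preserves a continuous reduction of the frame bundle, \cite{Br}. They then use topological restrictions on reductions over a sphere. The WP flow is singular and is not uniformly hyperbolic, so only a measurable reduction is available. Moreover, for $N\ge2$ the WP curvature is bounded away neither from $0$ nor from $-\infty$. We know of no earlier ergodicity result for the WP frame flow with $N\ge2$.

\subsection{The unitary frame flow}
Let $\Gamma$ be a subgroup of finite index in the mapping class group. The unitary frame flow moves a unitary frame $(v,e_2,\dots,e_N)$ of $\T/\Gamma$ by parallel transport along the geodesic with tangent $v$. It is an extension of the geodesic flow by the group $U(N-1)$. It preserves the probability measure that is locally the product of Liouville measure and Haar measure.

\begin{theorem'}
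For all $g$, $n$ and $\Gamma$ the WP unitary frame flow on $\T/\Gamma$ is ergodic and Bernoulli.
\end{theorem'}

\begin{corollary'}
Along almost every WP geodesic, every parallel unitary frame is equidistributed in the unitary frame bundle. The ergodic components of the orthonormal frame flow are the level sets of the matrix of the complex structure.
\end{corollary'}

Both statements are proved in Section \ref{erg}. We obtain no rate of mixing.

\subsection{Parallel transport near the strata}
Suppose that the flow preserves a measurable reduction to a subgroup $H$ of $U(N-1)$. In Section \ref{ends} we find two orbits of ends of geodesics for which the reduction is continuous along the geodesics sharing an end. In Section \ref{near} we join two such ends by a geodesic that follows a stratum for a long time. It moves quickly in some factors of the stratum and slowly in the rest. Two kinds of elements of $H$ result.

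First, Dehn twisting one end turns the complex line normal to the stratum. A single twist changes the angle very little, and many twists produce an interval of angles. Second, the slow motion approximates an arbitrary geodesic segment in a smaller Teichm\"uller space. Polygons of such segments produce the whole Riemannian holonomy group of that space. Together these give $U(1)\times U(N-2)\subset H$. We exclude the remaining invariant splitting by varying the direction in a flat when $N\ge4$, and by an involution when $N=3$.

The analytic input is Wolpert's description of gradients and Hessians of geodesic-length, \cite{W08,W09}. Producing elements of $H$ from geodesics that follow an axis is in the spirit of Brin's transitivity group and its homoclinic description, \cite{Br,CL}. The lemmas of Section \ref{cat} are variants of arguments of Brock, Masur and Minsky, \cite{BMM}. Rays converging to a stratum were studied by Brock and Modami, \cite{BM}, and geodesics that stay close to a stratum for a long time by Burns, Masur, Matheus and Wilkinson, \cite{BMMW}.

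\section{Preliminaries}

\subsection{Strata, ends and lines}\label{cat}
We use the following facts from \cite{Ma,W87,DW,W03,Ya}. The space $\T$ is geodesically convex, and its completion $\Tbar$ is $CAT(0)$. For a multicurve $\sigma$ the stratum $\T(\sigma)$ consists of the surfaces with nodes at $\sigma$. Its closure is convex, is fixed pointwise by the Dehn twists about $\sigma$, and is the metric product of the completed Teichm\"uller spaces of the components of the complement of $\sigma$. A geodesic starting in $\T$ can leave $\T$ only at its last point. A pseudo-Anosov class has a unique axis. The distance to the closure of $\T(\sigma)$ is at most $(2\pi\sum_{\delta\in\sigma}\ell_\delta)^{1/2}$, where $\ell_\delta$ denotes geodesic-length, \cite[Cor. 4.10]{W08}.

An {\em end} is an asymptote class of infinite rays, and ends have the cone topology, \cite[II.8]{BH}. From each $x\in\T$ there is a unique ray to an end $\xi$. It lies in $\T$, and its unit tangent $v_\xi(x)$ is continuous in $x$ and $\xi$. Convergence of ends is equivalent to convergence of these tangents at one point. A {\em line} is a complete unit speed geodesic in $\T$. By the flat strip theorem at most one line joins two ends.

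Let $u(t)$ be the distance from a unit speed geodesic $\gamma(t)$ to a point of $\T$, or to a geodesic of $\T$ on which the nearest point is interior. The function $u$ is convex. Where $u>0$, Riccati comparison gives
\begin{equation}\label{ric}
u''\ge\kappa\,\min\{u,1\}\,(1-u'^2),
\end{equation}
with $\kappa>0$ uniform for $\gamma(t)$ over a compact subset of moduli space.

\begin{lemma}\label{join}
\begin{enumerate}
\item[(a)] If two ends $\eta,\xi$ make an angle sufficiently close to $\pi$ at a given $x\in\T$, then they are joined by a line with a tangent as close as desired to $v_\xi(x)$. In particular, being joined is an open condition and the line varies continuously.
\item[(b)] Let $h_k$ be isometries with $h_kx\to\omega^+$ and $h_k^{-1}x\to\omega^-$. If $\xi_k\to\xi$ and $\xi$ is joined to $\omega^-$, then $h_k\xi_k\to\omega^+$.
\item[(c)] If $\phi$ is pseudo-Anosov and its axis has ends $\phi^\pm$, then $\phi^k\xi\to\phi^+$ for each end $\xi\ne\phi^-$.
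\end{enumerate}
\end{lemma}
\prf (a) Let the angle exceed $\pi-\epsilon'$. Take distant points $x_1,x_2$ on the two rays, and let $z$ be the point of $[x_1,x_2]$ nearest to $x$. At $x$ the angles from $z$ to $x_1$ and to $x_2$ are at most $\pi/2$, and hence at least $\pi/2-\epsilon'$. Along $[x,z]$ the distances to $x_1$ and $x_2$ are convex and their sum is nonincreasing. Both derivatives therefore remain in $[-\epsilon',\epsilon']$. By (\ref{ric}), $d(x,z)\to0$ as $\epsilon'\to0$. Let $x_1,x_2$ tend to infinity and take a limit of the tangents at $z$.

(b) Take $x$ on the line from $\omega^-$ to $\xi$. The angle at $x$ between $h_k^{-1}x$ and $\xi_k$ tends to $\pi$. So the angle at $h_k^{-1}x$ between $x$ and $\xi_k$ tends to $0$. Now apply $h_k$.

(c) Integrate (\ref{ric}) along the axis for the distances to points tending to $\xi$. The angle between the axis at time $t$ and the direction of $\xi$ tends to $0$ as $t\to-\infty$. Now apply $\phi^k$. \qed

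\begin{lemma}\label{expo}
Let the ray $c$ spend a set of times of positive lower density over a compact subset of moduli space. For $x$ in a bounded subset of $\T$, the asymptotic ray $c_x$ from $x$ satisfies $d(c(t),c_x(t+t_x))\le Ce^{-t/C}$ for large $t$, with $t_x$ continuous in $x$.
\end{lemma}
\prf The distance $u(t)$ from $c(t)$ to $c_x$ is convex and bounded. So it is nonincreasing and $u'=O(1/t)$. By (\ref{ric}) it decreases by a definite factor on an interval of fixed length about each late visit to the compact set. Hence it decays exponentially. If $\varphi(t)$ is the parameter of the nearest point, then $\varphi(t)-t$ changes by at most $2u(t)$ after time $t$. Let $t_x$ be its limit. \qed

\subsection{Estimates for geodesic-length}
Tangent vectors are harmonic Beltrami differentials $\mu$. We write $\langle\ ,\ \rangle$ for the Riemannian metric, $D$ for its connection and $J$ for the complex structure. Curves are simple, essential and not peripheral. Set $\lambda_\beta=\grad\ell_\beta^{1/2}$. On the hyperbolic surface set $\PP_\beta=\sum e^{-2d(\cdot,\tilde\beta)}$, summed over the lifts $\tilde\beta$ of the geodesic $\beta$. The following results are from \cite{W08}. The constants are uniform when the lengths involved are bounded above.

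\begin{enumerate}
\item[(W1)] The functions $\ell_\beta$ and $\ell_\beta^{1/2}$ are convex, and $\hess\ell_\beta(\mu,\mu)$ is comparable to $\int|\mu|^2\PP_\beta\,dA$. Pointwise $|\grad\ell_\beta|\le C\PP_\beta$. Both $\PP_\beta$ and $\|\lambda_\beta\|$ are bounded. (Corollary 3.4, Theorem 3.11, Lemma 3.16 and its proof.)

\item[(W2)] We have $\|\lambda_\beta\|^2=1/(2\pi)+O(\ell_\beta^3)$. For distinct disjoint curves $\alpha,\beta$ the Hermitian pairing of $\grad\ell_\alpha$ and $\grad\ell_\beta$ is $O(\ell_\alpha^2\ell_\beta^2)$. So is the double coset sum $\sum e^{-2d(\tilde\alpha,\tilde\beta)}$. For a pants decomposition the $\lambda_\beta$ form a uniformly independent complex frame. (Lemma 3.12 and its proof, Theorem 4.3.)

\item[(W3)] We have $D_V\lambda_\beta=3\ell_\beta^{-1/2}\langle J\lambda_\beta,V\rangle J\lambda_\beta+O(\ell_\beta^{3/2}\|V\|)$. (Theorem 4.7.)

\item[(W4)] Represent the annular cover of $\beta$ as the strip $0<\Im\zeta<\pi$ modulo $\ell=\ell_\beta$. Write $\mu=-4\sin^2(\Im\zeta)\,\overline\varphi$ with $\varphi=\sum a_je^{2\pi ij\zeta/\ell}$. Then $d\ell(\mu)=-4\ell\,\Re a_0$, and $\hess\ell(\mu,\mu)$ is the sum of a Hermitian form and
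\[
-8\ell\,\Re\sum_j\frac{a_ja_{-j}}{1+(2\pi j/\ell)^2}.
\]
(Theorem 3.3.)

\item[(W5)] For curves in the complement of $\sigma$, the pairings of gradients extend continuously to $\T(\sigma)$ with their values for the stratum. (Lemma 4.2.) The same holds for their Hessians evaluated on complex combinations of such gradients, \cite{W09}.
\end{enumerate}

From (W4) and the mean value estimate, the $L^2$ norm over the unit neighborhood $\mathcal N$ of $\beta$ satisfies
\begin{equation}\label{first}
|d\ell_\beta(\mu)|\le\int_\beta|\mu|\,ds\le C\ell_\beta\|\mu\|_{L^2(\mathcal N)}.
\end{equation}
Here $C$ depends only on a lower bound for the injectivity radius along $\beta$.

\begin{lemma}\label{cross}
Let $\beta,\beta'$ have bounded length and lie in different components of the complement of $\sigma$. Suppose that $r=\max_{\delta\in\sigma}\ell_\delta^{1/2}$ is bounded. If $V$ is $\grad\ell_{\beta'}$ or $J\grad\ell_{\beta'}$, then
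\[
\langle\grad\ell_\beta,V\rangle=O(r^4)\quad\mbox{and}\quad\|\hess\ell_\beta(V,\cdot)\|=O(r^2).
\]
\end{lemma}
\prf Consider the integral of $\PP_\beta$ outside the component containing $\beta$. After unfolding, it is bounded by a sum of integrals of $e^{-2d(\cdot,\tilde\beta)}$ over half planes cut off by lifts of $\sigma$. Their distances $d$ from $\tilde\beta$ are bounded below by the collar lemma, and each contributes $O(e^{-2d})$. By (W2) the total is $O(r^4)$. The same holds for $\beta'$, so $\int\PP_\beta\PP_{\beta'}\,dA=O(r^4)$. By (W1) both the pairing and $\hess\ell_\beta(V,V)$ are $O(r^4)$. Finally apply the Cauchy--Schwarz inequality to the bounded positive form $\hess\ell_\beta$. \qed

\medskip
The field $X_\delta=\ell_\delta^{3/2}J\lambda_\delta=\frac14J\grad\ell_\delta^2$ generates the Fenchel--Nielsen twist. Its flow preserves $\ell_\delta$, and its time one map is the Dehn twist, \cite{W82}. We need to know that it is very nearly a Killing field.

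\begin{lemma}\label{killing}
For $\ell=\ell_\delta$ bounded, $\langle D_VX_\delta,V\rangle=O(e^{-1/\ell}\|V\|^2)$.
\end{lemma}
\prf The left side is $-\frac14\hess\ell^2(V,JV)$, to which Hermitian forms do not contribute. In $\hess\ell^2=2\ell\hess\ell+2(d\ell)^2$ the two terms in $\Re a_0^2$ cancel by (W4). The part that is not Hermitian is thus
\[
-16\ell^2\,\Re\sum_{j\ne0}\frac{a_ja_{-j}}{1+(2\pi j/\ell)^2}.
\]
We may assume that $\ell$ is small and $\|\mu\|=1$. On the lines $\Im\zeta=2\ell$ and $\Im\zeta=\pi-2\ell$ the injectivity radius is bounded below. So $\mu$ is bounded there and $|\varphi|\le C\ell^{-2}$. For $j>0$, estimate $a_j$ on the first line and $a_{-j}$ on the second. This gives $|a_ja_{-j}|\le C\ell^{-4}e^{-j(2\pi^2/\ell-8\pi)}$, and we sum over $j$. \qed

\section{Invariant reductions and ends}\label{ends}
Passing to a subgroup, we assume that $\Gamma$ is torsion free. For a closed subgroup $H\subset U(N-1)$, an {\em $H$-structure} on an $N$-dimensional Hermitian space is an $H$-orbit of unitary frames. Its frames share their first vector, and its stabilizer in the unitary group is a copy of $H$.

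Suppose that the frame flow is not ergodic. The invariant $L^2$ functions form a representation of $U(N-1)$. Since the geodesic flow is ergodic, only the constants are fixed. The Peter--Weyl theorem then gives a nonzero flow invariant equivariant map from frames to a nontrivial irreducible representation. By ergodicity of the geodesic flow its values lie in a single orbit almost everywhere. Choose a point of that orbit. Its stabilizer is a {\em proper} closed subgroup $H$. Its preimage is a measurable $\Gamma$-invariant field $s(v)$ of $H$-structures with first vector $v$, parallel along geodesics. We keep this assumption until Section \ref{bern}.

We use these facts from \cite{BMW}. At distance $\epsilon$ from $\Tbar-\T$ the curvature is bounded by a power of $1/\epsilon$. The $\epsilon$-neighborhood of $\Tbar-\T$ has volume $O(\epsilon^4)$ in the quotient. Almost every vector has smooth stable and unstable manifolds, given by its horospheres. These laminations are absolutely continuous, \cite[Section 3]{BMW}. Specifically, a null set meets almost every weak stable manifold in a null set, and the vectors whose unstable manifolds meet a given null subset of such a manifold form a null set.

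\begin{theorem}\label{match}
There are $\Gamma$-invariant sets of ends $\Xi^-$ and $\Xi^+$ with the following properties.
\begin{enumerate}
\item[(a)] At each point of $\T$ the directions to $\Xi^-$ are dense, and so are the directions to $\Xi^+$.
\item[(b)] For each $\xi\in\Xi^+$ there is a continuous field $s_\xi$ of $H$-structures on $\T$, with first vector $v_\xi$, parallel along the rays to $\xi$. For each $\eta\in\Xi^-$ there is such a field $s_\eta$ with first vector $-v_\eta$. The fields depend $\Gamma$-equivariantly on the ends.
\item[(c)] On a line from $\eta\in\Xi^-$ to $\xi\in\Xi^+$ we have $s_\eta=s_\xi$.
\end{enumerate}
\end{theorem}
\prf Choose a compact set $K$ of unit vectors of $\T/\Gamma$, of measure greater than $1/2$, on which $s$ is continuous. There is a conull set $\Omega$, invariant under the flow and $\Gamma$, on which $s$ is parallel and whose orbits have three properties in both time directions:
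\begin{itemize}
\item they are dense in the quotient;
\item they visit $K$ with frequency greater than $1/2$;
\item their distance from $\Tbar-\T$ is at least $1/(2|t|)$ for large $|t|$.
\end{itemize}
The last property follows from the Borel--Cantelli lemma, since the orbits entering the $\epsilon$-neighborhood in a unit time interval have measure $O(\epsilon^3)$.

Let $v\in\Omega$ have ray $c$ and end $\xi$. For $x\in\T$, transport along $c$ up to time $t$, across the short segment to $c_x(t+t_x)$, and back along $c_x$ to $x$. By Lemma \ref{expo}, the paths for times at most one apart differ by the boundary of a ruled disc of exponentially small area. The curvature on the disc is polynomially bounded in $t$. The transports therefore converge, locally uniformly in $x$. Let $s_\xi(x)$ be the image of $s(v)$ under the limit. This field is continuous and is parallel along the rays to $\xi$.

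Suppose that $v_\xi(x)\in\Omega$. The two synchronized orbits lie in $K$ simultaneously at arbitrarily large times, and their distance tends to zero. Hence $s_\xi(x)=s(v_\xi(x))$. The limit transports compose, so $s_\xi$ does not depend on $v$ and is equivariant. Define $s_\eta$ in the same way with time reversed.

Now choose $v\in\Omega$ whose weak stable manifold meets the complement of $\Omega$ in a null set $B$. Choose $w\in\Omega$ so that no $\Gamma$-translate of its unstable manifold meets $B$. Let $\Xi^+$ be the orbit of the forward end of $v$, and $\Xi^-$ the orbit of the backward end of $w$. Every line from $\Xi^-$ to $\Xi^+$ has its tangents in $\Omega$, which gives (c). Density of the two orbits gives (a). \qed

\section{Geodesics near a stratum}\label{near}

\subsection{Drift and the decay of boundary lengths}
For a curve $\delta$ and a unit speed geodesic $\gamma$ set
\[
r=\ell_\delta^{1/2},\quad a=\langle\lambda_\delta,\dot\gamma\rangle=r',\quad b=\langle J\lambda_\delta,\dot\gamma\rangle,\quad\rho=|a+ib|,\quad p=\langle X_\delta,\dot\gamma\rangle=r^3b.
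\]
Let $\theta$ be a primitive of $3b/r$. For $r$ bounded, (W3) and Lemma \ref{killing} give
\begin{equation}\label{ode}
\begin{gathered}
D_t(e^{-i\theta}\lambda_\delta)=O(r^3),\qquad\bigl((a+ib)e^{i\theta}\bigr)'=O(r^3),\\
r''=3b^2/r+O(r^3),\qquad p'=O(e^{-1/r^2}).
\end{gathered}
\end{equation}

Let $Y$ be a proper essential subsurface of complexity one, that is, a one-holed torus or a four-holed sphere; holes may be punctures. Let $\psi_Y\in\Gamma$ be supported on $Y$ and pseudo-Anosov there, with axis $A_Y$ in the Teichm\"uller space of $Y$. The points of $\overline{\T(\partial Y)}$ whose $Y$-coordinate lies on $A_Y$ form a closed convex set $C_Y$.

Fix a curve $\beta_0\subset Y$, put $\beta_j=\psi_Y^j\beta_0$, and index the fundamental segments of $A_Y$ by $j$. Over the $j$th segment the curves $\beta_j$ and $\beta_{j+1}$ have bounded length. By (W1) this persists at a small fixed distance. Let $\U_Y$ be the corresponding open metric neighborhood of $C_Y$. It is convex.

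\begin{definition}
A model geodesic for $Y$ is a complete unit speed geodesic $\bar\gamma$ in $C_Y$ with nonzero speed along $A_Y$. A unit speed geodesic $\gamma$ in $\T$, defined for $0\le t\le L\le\infty$, drifts along $Y$ if it lies in $\U_Y$ and $d(\gamma(t),\bar\gamma(t))$ is bounded for a model geodesic $\bar\gamma$.
\end{definition}

Constants below may depend on this bound and on a lower bound for the speed along $A_Y$, but not on $L$. We assume that $L$ is large and put $\tau(t)=\min\{t,L-t\}$.

\begin{lemma}\label{drift}
Let $\gamma$ drift along $Y$ and let $\delta$ be a boundary curve of $Y$. Then for $R\ge1$
\[
r\le C/\tau\quad\mbox{and}\quad\int_{\tau\ge R}(r^2+\rho)\,dt\le C/R.
\]
The line $\C\lambda_\delta$ is parallel on $\{\tau\ge R\}$ up to an error $O(R^{-2})$. If $r$ is least at $t_0$, then for $j\ge2$
\begin{equation}\label{powers}
\Bigl|\int_{t_0}^tr^j\,dt\Bigr|\le C_j\,r(t)^{j-1}.
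\end{equation}
Every ray of $\T$ asymptotic to a model geodesic for $Y$ eventually drifts along $Y$.
\end{lemma}
\prf Let $j(t)$ index the fundamental segment under $\bar\gamma(t)$. Consecutive curves $\beta_j$ fill $Y$, so the length of $\beta_i$ at $\gamma(t)$ is bounded in terms of $|i-j(t)|$. By the collar lemma it is bounded below, and it tends to infinity with $|i-j(t)|$.

Fix a large $L_0$. Given $t$, choose a sign with $t\pm L_0\in[0,L]$ and let $\beta=\beta_{j(t\pm L_0)}$. This curve is longer by at least one at time $t$ than at time $t\pm L_0$. Convexity gives
\begin{equation}\label{speed}
|\ell_\beta'(t)|\ge1/L_0.
\end{equation}
By (\ref{first}) the differential $\dot\gamma(t)$ has a definite $L^2$ norm on the unit neighborhood of $\beta$. The curves $\beta$ and $\delta$ bound a common pair of pants with bounded boundary lengths. The hexagon formula gives $e^{d(\beta,\delta)}\le C/\ell_\delta$, so $\PP_\delta\ge c\ell_\delta^2$ on that neighborhood. By (W1),
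\[
\ell_\delta''\ge c\,\ell_\delta^2.
\]
For finite $L$, integration gives $\ell_\delta'^2\ge c(\ell_\delta^3-\ell_\delta(t_0)^3)$. This implies (\ref{powers}) and $r\le C/\tau$. For a ray we apply the latter bound to initial segments.

Since $r$ is convex, $|a|\le C/\tau^2$. On a dyadic range $R\le\tau\le2R$, the formula for $r''$ gives $\int b^2/r\le C/R^2$. Hence $\int|b|\le C/R$ there, by the Cauchy--Schwarz inequality. Summing over dyadic ranges proves the integral bound. The assertion about $\C\lambda_\delta$ follows from (\ref{ode}).

Finally consider rays asymptotic to $\bar\gamma$. Their distance to $C_Y$ is convex and bounded, so it decreases to a limit. A ray that starts in $\U_Y$ drifts, and hence comes arbitrarily close to $\overline{\T(\partial Y)}$. From then on it stays close to an asymptotic ray in that product. The $Y$-coordinate of the latter converges to $A_Y$ by Lemma \ref{expo}. So the limit is zero for rays starting in $\U_Y$.

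Suppose that another ray has limit $d_0>0$. Then $d_0$ is at least the radius $\epsilon_0$ of $\U_Y$. A late point of the ray lies within $d_0-\epsilon_0/2$ of a point of $\U_Y\cap\T$. The asymptotic rays from the two points stay within that distance, which contradicts the definition of $d_0$. \qed

\subsection{Excursions and their parallel transport}
\begin{definition}
A configuration consists of one or two disjoint subsurfaces $Y$ of complexity one, called fast, whose boundaries form a multicurve $\sigma$ with at most two components, together with a product $\Psi$ of positive powers of the $\psi_Y$. The union $Z$ of the other components of the complement of $\sigma$ is called slow.
\end{definition}

We write $\T_Z$ for the Teichm\"uller space of $Z$, which may be a point. The class $\Psi$ translates a geodesic in $\prod A_Y\times\{z\}\subset\T(\sigma)$. This is a model geodesic for each fast subsurface. Its ends $\omega^\pm$ do not depend on $z$. Let $\U=\bigcap\U_Y$.

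We first construct a frame. Let $\gamma$ drift along each fast subsurface, with a fixed filling family of curves of $Z$ of bounded length. Fix a pants decomposition $P$ of $Z$, and let $\mathcal Z$ be the complex span of the $\grad\ell_\beta$, $\beta\in P$. Let $\Pi$ be the orthogonal projection onto the complement of the complex span of the $\lambda_\delta$, $\delta\in\sigma$. For each fast $Y$, let $v_Y$ be the orthogonal projection of $\dot\gamma$ to the complex line through $\Pi\grad\ell_{\beta_{j(t)}}$. In error terms, $r$ and $\rho$ denote maxima over $\sigma$.

\begin{lemma}\label{fast}
For $R$ large, on $\{\tau\ge R\}$ the field $v_Y$ has norm bounded below and is parallel up to an error $O(1/R)$.
\end{lemma}
\prf By (W2) and (W3) we have $D_t\Pi=O(r^3)$. Put $\beta=\beta_{j(t)}$ and $e=\Pi\grad\ell_\beta$. Then
\[
e=\grad\ell_\beta+O(r^3),\qquad D_te=\Pi D_t\grad\ell_\beta+O(r^3).
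\]
The curves of $\sigma$ and $P$ and the curves $\beta_{j(t)}$ of the fast subsurfaces form a pants decomposition of bounded length. Its frame vectors other than $\lambda_\beta$ span a complex hyperplane. By Lemma \ref{cross}, the projections of $e$ and $D_te$ to that hyperplane are $O(r^3)$ and $O(r^2)$ respectively. So the projection onto $\C e$ has covariant derivative $O(r^2)$.

The same comparison shows that replacing $\beta$ by another curve of bounded length in $Y$ changes $\C e$ by $O(r^3)$. This bounds the jumps when $j(t)$ changes. Together with (\ref{speed}) it also bounds $\|v_Y\|$ below. Now integrate using Lemma \ref{drift}. \qed

\medskip
Call $\eta\in\Xi^-$ {\em incoming} if a line $c_\eta$ joins it to $\omega^+$. Call $\xi\in\Xi^+$ {\em outgoing} if a line $c_\xi$ joins $\omega^-$ to it. By Lemma \ref{drift} we can parametrize so that $c_\eta[0,\infty)$ and $c_\xi(-\infty,0]$ lie in $\U$.

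The ray $c_\eta[0,\infty)$ is a limit of segments ending on the model geodesic. By convexity the length of each curve of $Z$ is bounded along it, and therefore converges. The limiting lengths define a point $y_\eta\in\T_Z$, and the ray approaches the slice of $\T(\sigma)$ with slow coordinate $y_\eta$. Define $y_\xi$ in the same way.

The points $y_\eta$ are dense in $\T_Z$. Indeed, given $z$, take $x\in\T$ close to a model geodesic with slow coordinate $z$. By Theorem \ref{match}(a) and Lemma \ref{join}(a) some line $c_\eta$ passes close to $x$. From then on it stays close to the model geodesic. The points $y_\xi$ are dense for the same reason.

The normalized vectors $\lambda_\delta$ and $v_Y$, together with the gradients for $P$, identify the tangent space at $c_\eta(t)$ with
\[
\C^\sigma\oplus\C^{\{Y\}}\oplus T_{y_\eta}\T_Z.
\]
The identification is asymptotically unitary as $t\to\infty$. Choose a subsequential limit $S_\eta$ of the $H$-structures $s_\eta(c_\eta(t))$ in this space. Choose $S_\xi$ in the same way as $t\to-\infty$.

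Fix an incoming $\eta$ and an outgoing $\xi$. Let $T_\delta\in\Gamma$ be a fixed power, say the $q$th, of the Dehn twist about $\delta$. Consider
\[
h=\Psi^k\prod_{\delta\in\sigma}T_\delta^{m_\delta}.
\]
The twists fix the stratum, so $h^{\pm1}x\to\omega^\pm$ as $k\to\infty$, uniformly in the $m_\delta$. By Lemma \ref{join}, for large $k$ a line $\gamma$ joins $\eta$ to $h\xi$. With a suitable parameter, and again uniformly in the $m_\delta$,
\begin{equation}\label{windows}
\dot\gamma(0)\to\dot c_\eta(0),\qquad h^{-1}\dot\gamma(L)\to\dot c_\xi(0),
\end{equation}
where $L$ is comparable to $k$. We call $\gamma[0,L]$ an {\em excursion}. By convexity it drifts along each fast subsurface and each curve of $Z$ has bounded length on it. The constants do not depend on $k$ or the $m_\delta$.

For $\delta\in\sigma$ let $r=\ell_\delta^{1/2}$ have its minimum $r_0$ at $t_0$. Since $r_0\le C/L$, (\ref{windows}) shows that $\tau(t_0)\to\infty$. Put $p_0=p(t_0)$ and define the {\em phase}
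\[
\Theta_\delta=3p_0\int_0^Lr^{-4}\,dt.
\]
By (\ref{ode}) and (\ref{powers}), for $t_1\le t_0\le t_2$ we have
\begin{equation}\label{clairaut}
\begin{gathered}
p(t)=p_0+O(r(t)^{20}),\\
\theta(t_2)-\theta(t_1)=3p_0\int_{t_1}^{t_2}r^{-4}\,dt+O\bigl(r(t_1)^{15}+r(t_2)^{15}\bigr).
\end{gathered}
\end{equation}

\begin{theorem}\label{transport}
Suppose that $k\to\infty$ and $e^{-i\Theta_\delta}\to z_\delta$ along a sequence of excursions. Let $\mathcal P$ be parallel transport along the geodesic of $\T_Z$ from $y_\eta$ to $y_\xi$. Then
\[
S_\xi=\bigl(\operatorname{diag}(z_\delta)\oplus1\oplus\mathcal P\bigr)S_\eta.
\]
\end{theorem}
\prf We compute parallel transport along $\gamma$ from time $R$ to time $L-R'$. We first let $k\to\infty$, and then let $R,R'\to\infty$ along the sequences defining $S_\eta$ and $S_\xi$, with $R'\ge R$. By Theorem \ref{match} and (\ref{windows}), the limit carries $S_\eta$ to $S_\xi$.

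Since $p_0\to0$, (\ref{ode}) and (\ref{clairaut}) show that the limit multiplies $\lambda_\delta$ by $z_\delta$. By Lemma \ref{fast} it fixes the fast coordinates. Transport is unitary, so it remains to find the block on $\mathcal Z$.

Let $W$ be a parallel unit field with $W(R)\in\mathcal Z$. Expand $\dot\gamma$ and $W$ in the frame of the pants decomposition, and let $v_Z$ and $W_Z$ be their parts in $\mathcal Z$. We have $W=W_Z+O(1/R)$. The coefficient of $\lambda_\delta$ in $\dot\gamma$ is $O(\rho+r^3)$. For $\beta\in P$, Lemma \ref{cross} gives
\begin{equation}\label{slow}
\frac d{dt}\langle W,\grad\ell_\beta\rangle=\hess\ell_\beta(v_Z,W_Z)+O\bigl(r^2+\rho+\|v_Z\|/R\bigr).
\end{equation}
The same equation holds for $JW$.

Let $y:[0,1]\to\T_Z$ be the geodesic from $y_\eta$ to $y_\xi$. For $R$ and $k$ large, the two endpoints of our segment are close to points of $\T(\sigma)$ with slow coordinates $y_\eta$ and $y_\xi$. By convexity the whole segment is equally close to the product geodesic between those points. It follows that for each curve $\beta\subset Z$ the convex functions $\ell_\beta(\gamma(uL))$ converge to $\ell_\beta(y(u))$ for $0<u<1$. Their derivatives in $u$ then converge locally uniformly.

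Choose finitely many curves whose gradients span the real tangent space of $\T_Z$ along $y$. For each of them $\ell_\beta'=\langle v_Z,\grad\ell_\beta\rangle+O(r^3)$. By (W5) we conclude that $Lv_Z(uL)\to y'(u)$ locally uniformly, and that
\[
\|v_Z\|\le C\sum|\ell_\beta'|+Cr^3.
\]
The variation of a convex function is at most twice its oscillation. Hence $\int\|v_Z\|\,dt$ is bounded. The part of this integral where $\tau\le\epsilon L$ is small when $\epsilon$ is small and $R$ and $k$ are large.

By Lemma \ref{drift} the error in (\ref{slow}) therefore has integral $O(1/R)$, and the main term contributes little where $\tau\le\epsilon L$. On $[\epsilon L,(1-\epsilon)L]$ rescale time by $L$. By (W5) the coefficients of the main term converge uniformly to those of the equation of parallel transport along $y$. Gronwall's inequality shows that the limiting block is $\mathcal P$. \qed

\subsection{Variation of the phase under twisting}
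We keep $\eta$ and $\xi$ fixed. For a given $\delta\in\sigma$ we write $m=m_\delta$ and $\Theta=\Theta_\delta$. We determine the phase for large $m$, find a value of $m$ with small phase, and then bound the effect of one twist.

\begin{lemma}\label{collision}
Fix a large $k$. As $|m|\to\infty$ we have $r_0\to0$ and $e^{i\Theta}\to-1$, uniformly in the twist about the other curve of $\sigma$, if there is one.
\end{lemma}
\prf Take a curve $\alpha$ that crosses $\delta$ and misses the rest of $\sigma$. Only curves of $\sigma$ can become short on an excursion. If $r_0$ is bounded below, then so is the injectivity radius along $\alpha$. By (\ref{first}), $\log\ell_\alpha$ then changes by a bounded amount, since $L$ is bounded. But $\ell_\alpha(\gamma(L))\to\infty$ as $|m|\to\infty$. Hence $r_0\to0$.

We have $|r'|\le\rho$ and $|\rho'|\le Cr$. So $r+\rho\ge c_k>0$ on $[0,L]$. For a small $\epsilon$ let $[t_1,t_2]=\{r\le\epsilon\}$. By (\ref{clairaut}), at both endpoints $|b|\le Cr_0^3\epsilon^{-3}+C\epsilon^{17}$. Also $\rho\ge c_k/2$ there, and $a(t_1)<0<a(t_2)$. The quantity $(a+ib)e^{i\theta}$ changes by $O(\epsilon^2)$ on the interval. Therefore $e^{i(\theta(t_2)-\theta(t_1))}\to-1$ when $r_0\to0$ and then $\epsilon\to0$. Finally, $\Theta$ differs from $\theta(t_2)-\theta(t_1)$ by $O(Lr_0^3\epsilon^{-4}+\epsilon^{15})$. \qed

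\medskip
From now on the other twist is held fixed, and $\gamma_m$ denotes the line with twist $m$. Let $I=\{r\le2r_0\}$. The bound for $r'$, (\ref{powers}) and the convexity of $r$ give
\begin{equation}\label{bottom}
cr_0\le|I|\le C/r_0,\qquad\frac{|I|}{16r_0^4}\le\int_0^Lr^{-4}\,dt\le\frac{C|I|}{r_0^4}.
\end{equation}

\begin{lemma}\label{small}
For each large $k$ there is an $m$ with $\Theta=O(L^{-2})$.
\end{lemma}
\prf Let $B_\eta$ and $B_\xi$ be Busemann functions. The convex function $F_m=B_\eta+B_\xi\circ h^{-1}$ attains its minimum $G(m)$ exactly on $\gamma_m$.

We first show that $G$ has a least value. On a bounded subset of $\overline{\T(\delta)}$ the function $F_0$ exceeds $G(0)$ by a positive constant. This follows from convexity along the perpendiculars to $\gamma_0$, each of which crosses the boundary of a thin compact tube about a segment of $\gamma_0$. Moreover $F_m=F_0$ on $\overline{\T(\delta)}$. As $|m|\to\infty$ the points $\gamma_m(t_0)$ remain bounded and approach that stratum. So $G(m)>G(0)$ for large $|m|$.

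Let $m$ minimize $G$. Let $\varphi$ be $0$ before $I$, equal to $\pm q$ after $I$, and linear on $I$. Move each point $\gamma_m(t)$ by the flow of $X_\delta$ for time $\varphi(t)$. The new path agrees with $\gamma_m$ before $I$ and with $T_\delta^{\pm1}\gamma_m$ after $I$. Its excess length is therefore an upper bound for $G(m\pm1)-G(m)$. By Lemma \ref{killing} its speed on $I$ is
\[
\bigl(1+O(e^{-1/r^2})\bigr)\bigl(1+2\varphi'p+\varphi'^2\|X_\delta\|^2\bigr)^{1/2}.
\]
Using (\ref{clairaut}) and (\ref{bottom}) we obtain
\[
0\le G(m\pm1)-G(m)\le\pm qp_0+Cr_0^6/|I|.
\]
Thus $|p_0|\le Cr_0^6/|I|$, and (\ref{bottom}) gives $|\Theta|\le Cr_0^2$. \qed

\begin{lemma}\label{step}
If $|\Theta(m)|\le1/16$, then $\Theta(m+1)-\Theta(m)=O(1/L)$.
\end{lemma}
\prf We first bound $r$ from below on $\gamma_m$. Put $\rho_0=\rho(t_0)=|p_0|r_0^{-3}$. By (\ref{ode}) and (\ref{powers}), $|r'|\le\rho\le\rho_0+Cr^2$. Hence $|I|\ge r_0/(\rho_0+Cr_0^2)$, and
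\[
|\Theta|\ge\frac3{16}\,\frac{\rho_0}{\rho_0+Cr_0^2}.
\]
The hypothesis forces $\rho_0\le Cr_0^2$. So $1/r$ has bounded derivative, and
\begin{equation}\label{lower}
r\ge c/L,\qquad|p_0|\le CL^{-5}.
\end{equation}

We next compare the two lines. Let $u(t)$ and $\tilde u(t)$ be the distances from $\gamma_{m+1}(t)$ to $\gamma_m$ and to $T_\delta\gamma_m$. Both are convex. Because of the shared ends, $u$ is nondecreasing and $\tilde u$ is nonincreasing. The twist $T_\delta$ moves a point by $O(r^3)$, so $|u-\tilde u|\le CL^{-3}$ on $[L/3,2L/3]$. Hence $u$ increases by $O(L^{-3})$ on this interval, and $u'\le CL^{-4}$ for $t\le L/3$.

Apply (\ref{ric}) near $t=0$, where the lines cross a fixed compact set. It gives $u(0)\le CL^{-4}$. Thus $u\le CL^{-3}$ on $[0,2L/3]$. In the same way $\tilde u\le CL^{-3}$ on $[L/3,L]$. After a bounded shift of parameter, the functions $r$ on the two excursions therefore differ by $O(L^{-3})$. By (\ref{lower}) the two integrals $\int r^{-4}\,dt$ are $O(L^5)$ and differ by $O(L^3)$.

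It remains to compare the values of $p_0$. The middle thirds of the two excursions are within $CL^{-3}$ of each other. Join corresponding endpoints by segments and fill in with geodesics. The variation field has norm $O(L^{-3})$, and $r\le C/L$ on the resulting strip. On each of its geodesics $\int b^2/r\le C$ by (\ref{ode}), and so $\int\rho\le C$. Let $\chi$ be the one-form dual to $X_\delta$. By (W3),
\[
\|\chi\|\le Cr^3,\qquad\|d\chi(\dot\gamma,\cdot)\|\le C(r^2\rho+r^6).
\]
By Stokes' theorem the integrals $\int\chi=\int p\,dt$ over the two middle thirds differ by $O(L^{-5})$. By (\ref{clairaut}) the two values of $p_0$ differ by $O(L^{-6})$. Substituting in the definition of $\Theta$ proves the lemma. \qed

\begin{theorem}\label{rotation}
For each $\delta\in\sigma$, all rotations of the $\delta$-coordinate fix $S_\eta$ and $S_\xi$. Consequently $S_\xi=(1\oplus1\oplus\mathcal P)S_\eta$.
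\end{theorem}
\prf If $\sigma$ has a second curve $\delta'$, use Lemma \ref{collision} to choose $m_{\delta'}$ so that $|e^{i\Theta_{\delta'}}+1|\le1/k$ for all $m$. Start with the value of $m$ from Lemma \ref{small} and increase it. Since $r_0\to0$, (\ref{lower}) shows that $|\Theta|$ eventually exceeds $1/16$. Until then it moves in steps of size $O(1/L)$.

So for each $\vartheta\in[0,1/16)$ there is a sequence of excursions with $\Theta$ tending to $\vartheta$ or to $-\vartheta$. Apply Theorem \ref{transport} to this sequence and to one with $\Theta\to0$. It follows that rotation of the $\delta$-coordinate by $\vartheta$ fixes $S_\eta$ and $S_\xi$. These rotations generate the circle. \qed

\section{Ergodicity}\label{erg}

\subsection{The holonomy of the slow factor}\label{hol}
For $N=1$ the frame flow is the geodesic flow. Let $N\ge2$. There is a curve $\delta$ cutting off a subsurface $Y$ that is a one-holed torus or a disc with three punctures. Take $Y$ as the only fast subsurface. Then $Z$ is connected and $\T_Z$ has dimension $N-2$.

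\begin{corollary}\label{levi}
For every incoming $\eta$, the stabilizer of $S_\eta$ contains $U(1)\times1\times U(T_{y_\eta}\T_Z)$.
\end{corollary}
\prf The first factor is given by Theorem \ref{rotation}. Consider a closed geodesic polygon in $\T_Z$ based at $y_\eta$, whose vertices come alternately from incoming and outgoing ends. By the same theorem its holonomy fixes $S_\eta$. Both kinds of vertices are dense, so these polygons approximate the holonomy of every piecewise smooth loop.

The metric of $\T_Z$ is K\"ahler and negatively curved. It is therefore locally irreducible and not Ricci flat. By Berger's theorem, \cite[Chapter 10]{Be}, its holonomy group is the full unitary group unless it is locally symmetric. In that case it would be complex hyperbolic, with the same holonomy. \qed

\medskip
For $N=2$ this already contradicts the assumption that $H$ is proper. For $N\ge3$ the group $U(1)\times U(N-2)$ is a maximal connected subgroup of $U(N-1)$. So it is conjugate to the identity component of $H$.

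\subsection{Dimension at least four}
For $N\ge4$ the group $U(1)\times U(N-2)$ preserves exactly one complex line in $\C^{N-1}$. Each $H$-structure thus determines, continuously, a line $\mathcal L$ orthogonal to its first vector.

There are two disjoint subsurfaces $Y,Y'$ as in Section \ref{hol}, with distinct boundary curves $\delta,\delta'$. Take two tori if $g\ge2$, a torus and a disc if $g=1$, and two discs if $g=0$. The stratum $\T(\{\delta,\delta'\})$ contains a flat $A_Y\times A_{Y'}\times\{z\}$. For $0\le\vartheta\le\pi/2$ let $\omega_\vartheta$ be its end in the direction $(\cos\vartheta,\sin\vartheta)$.

Suppose that $\vartheta<\pi/2$ and that $\eta\in\Xi^-$ is joined to $\omega_\vartheta$. Along the joining line consider the cosine of the angle between $\C\lambda_\delta$ and the line $\mathcal L$ of $s_\eta$. By Lemma \ref{drift} it has a limit $f(\vartheta,\eta)$. Every $\vartheta$ admits such an $\eta$. By Lemma \ref{join} the same $\eta$ serves for nearby $\vartheta$, and the lines vary continuously. The convergence is locally uniform in $\vartheta$, again by Lemma \ref{drift}. So $f$ is continuous in $\vartheta$.

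For a dense set of $\vartheta$, the end $\omega_\vartheta$ is the forward end of a configuration in which $Y$ and $Y'$ are both fast. For these values Theorem \ref{rotation} shows that rotations of the $\delta$-coordinate preserve $\mathcal L$, so $f$ is $0$ or $1$. Comparison with one outgoing end shows that $f$ does not depend on $\eta$. By continuity $f$ is constant on $[0,\pi/2)$. At $\vartheta=0$, Corollary \ref{levi} identifies $\mathcal L$ with the $\delta$-coordinate. Hence $f=1$.

The same argument applies to $\delta'$ on $(0,\pi/2]$. For $0<\vartheta<\pi/2$ the line $\mathcal L$ is then asymptotic to both $\C\lambda_\delta$ and $\C\lambda_{\delta'}$. By (W2) these lines are asymptotically orthogonal, which is a contradiction.

\subsection{Dimension three}
For $N=3$ the identity component of $H$ is a maximal torus of $U(2)$. An $H$-structure determines an unordered pair of orthogonal lines. By Theorem \ref{rotation}, in any configuration the coordinate line of each curve of $\sigma$ belongs to the pairs of $S_\eta$ and $S_\xi$.

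Each of the three surfaces has an involution $\iota$ and two configurations whose ends $\omega_1^\pm$ and $\omega_2^\pm$ are fixed by $\iota$. In the first, $\sigma=\{\alpha,\alpha'\}$ and $\iota$ exchanges the two curves. In the second, $\sigma=\{\delta\}$ and $\iota$ preserves $\delta$.
\begin{itemize}
\item For $(g,n)=(2,0)$, let $\iota$ be the half turn that exchanges the two tori bounded by $\delta$. Let $\alpha$ lie in one torus and put $\alpha'=\iota\alpha$.
\item For $(g,n)=(0,6)$, let $\iota$ be the half turn that exchanges the two discs with three punctures bounded by $\delta$. Let $\alpha$ surround two punctures in one disc and put $\alpha'=\iota\alpha$.
\item For $(g,n)=(1,3)$, let $\iota$ be the elliptic involution, with punctures at $0$ and $\pm x$. Let $\delta$ bound an invariant disc containing all three. Let $\alpha,\alpha'$ bound an invariant annulus containing only the puncture $0$.
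\end{itemize}
In the first configuration the fast subsurface is the four-holed sphere in the complement of $\alpha\cup\alpha'$. The involution exchanges its holes in pairs, so it acts trivially on its Teichm\"uller space. In the second configuration for $(2,0)$ and $(0,6)$, both sides of $\delta$ are fast, with classes conjugate by $\iota$ and equal powers. For $(1,3)$ only the torus is fast, and $\iota$ acts trivially on its Teichm\"uller space. In all cases the ends are fixed.

The quotient by $\iota$, with its branch points marked, has complexity two. Lifting a power of a pseudo-Anosov map gives a pseudo-Anosov class $\phi$ commuting with $\iota$. Its ends differ from the $\omega_i^\pm$ by Lemmas \ref{expo} and \ref{drift}. Move the first configuration by a large negative power of $\phi$, and the second by a large positive power. Replace $\Psi_1,\Psi_2$ by powers that lie in $\Gamma$. By Lemma \ref{join} a line $c$ now joins $\omega_1^-$ to $\omega_2^+$. By uniqueness $\iota$ fixes it pointwise.

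By Lemma \ref{drift}, the lines $\C\lambda_\alpha$ and $\C\lambda_{\alpha'}$ are asymptotic in the past to orthogonal parallel line fields $\Lambda_\alpha$ and $\Lambda_{\alpha'}$ along $c$. The line $\C\lambda_\delta$ is asymptotic in the future to a parallel line field $\Lambda_\delta$. The involution exchanges the first two fields and preserves the third. The three fields are therefore distinct.

Choose $\eta$ incoming for the first configuration and $\xi$ outgoing for the second. By Lemma \ref{join}, for large $k$ a line $\gamma_k$ joins $\Psi_1^{-k}\eta$ to $\Psi_2^k\xi$. With suitable parameters,
\[
\gamma_k\to c,\qquad\Psi_1^k\gamma_k\to c_\eta,\qquad\Psi_2^{-k}\gamma_k\to c_\xi.
\]
By Theorem \ref{match} each $\gamma_k$ carries a parallel pair of lines. Pass to a limiting pair along $c$.

Far along $c_\eta$, the lines $\C\lambda_\alpha$ and $\C\lambda_{\alpha'}$ are close to the pair of $s_\eta$. The part of $\gamma_k$ from the translate of this ray to the distant past of $c$ drifts, with uniform constants. By Lemma \ref{drift} the limiting pair consists of $\Lambda_\alpha$ and $\Lambda_{\alpha'}$. The same argument at the other end shows that it contains $\Lambda_\delta$. This is a contradiction.

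\subsection{Mixing and equidistribution}\label{bern}
The assumption of Section \ref{ends} fails in every dimension, so the unitary frame flow is ergodic.

Let $F$ be an eigenfunction of frequency $\nu$. By ergodicity $|F|$ is constant and the eigenspace is one-dimensional. So $U(N-1)$ acts on $F$ by a character. The flip $\mathsf f(v,e_2,\dots,e_N)=(-v,e_2,\dots,e_N)$ reverses the flow and commutes with $U(N-1)$. Hence $F\cdot\overline{F\circ\mathsf f}$ descends to an eigenfunction of the geodesic flow of frequency $2\nu$. That flow is mixing, so $\nu=0$ and the frame flow is weakly mixing.

Rudolph proved that a weakly mixing compact group extension of a Bernoulli shift is Bernoulli, \cite{Ru}. Applied to the time $t$ maps, this proves the Theorem of the introduction for torsion free $\Gamma$. For general $\Gamma$ the flow is a factor of such a flow, and factors of Bernoulli systems are Bernoulli.

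For the Corollary, note that the equidistributed frames form a conull set invariant under $U(N-1)$. This set is thus a union of fibers over almost all unit vectors. On orthonormal frames the matrix of $J$ is invariant under the flow. The flow on each level set of this matrix is isomorphic to the unitary frame flow, and so is ergodic. \qed

\end{document}
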